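\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ma}{\mathfrak m}
\newcommand{\miso}{\mathfrak m_{\mathrm{iso}}}
\newcommand{\madm}{\mathfrak m_{\mathrm{ADM}}}
\newcommand{\cp}{\mathfrak c}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathrm R}
\newcommand{\HH}{\mathrm H}
\newcommand{\KK}{\mathrm K}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\CS}{\mathscr C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title[The Isoperimetric Penrose Inequality for multiple horizons]{The Isoperimetric Riemannian Penrose Inequality\\ for multiple horizons}
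\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Huisken's Isoperimetric mass bounds the total area of the horizon, in the sharp form predicted by Penrose, on every complete, orientable, one-ended $3$-manifold with nonnegative scalar curvature and compact outermost minimal boundary. Equality characterises the Schwarzschild manifold. The horizon may be disconnected, and nothing is required at infinity, not even the existence of a proper Inverse Mean Curvature Flow. In particular, the Riemannian Penrose Inequality for the ADM mass holds for multiple horizons under the optimal decay assumptions. The proof combines finitely many steps of Bray's conformal scheme with a bound for the Hawking mass that tracks harmonic conformal changes without any chart at infinity.
\end{abstract}

\maketitle

\noindent\underline{Keywords}: Penrose inequality, isoperimetric mass, multiple horizons, conformal flow, inverse mean curvature flow.

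\section{Introduction}

The total mass of an Asymptotically Flat $3$-manifold $(M,g)$ with nonnegative scalar curvature is classically measured by the flux integral $\madm$ of Arnowitt, Deser and Misner \cite{ADM}. By \cite{Bar,Chr}, this is a geometric invariant as soon as $g$ is $\CS^1_\tau$-Asymptotically Flat with $\tau>1/2$, that is, $|g_{ij}-\delta_{ij}|+|x||\partial g_{ij}|=O(|x|^{-\tau})$ in a chart at infinity. The Positive Mass Theorem \cite{SY} gives $\madm\ge0$. When $M$ is bounded by a horizon, Penrose \cite{Pen} predicted the stronger bound $|\partial M|\le16\pi\madm^2$.

Huisken and Ilmanen \cite{HI} proved this bound for each connected component of the horizon, by means of the weak Inverse Mean Curvature Flow (IMCF). Bray \cite{Bra} proved it for the whole horizon of a $\CS^2_\tau$-Asymptotically Flat manifold, by a conformal flow that was later carried over to higher dimensions \cite{BL,BZ}. Benatti, Fogagnolo and Mazzieri \cite[Theorem 1.1]{BFM} reached the optimal class $\CS^1_\tau$, $\tau>1/2$, for one component at a time. Our first statement replaces that component with the whole boundary.

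\medskip
\noindent\emph{Unless otherwise stated, $3$-manifolds are smooth, connected, orientable and complete, with one end and nonempty compact boundary. A minimal boundary is outermost if the interior contains no closed minimal surface.}

\begin{theorem}[Multiple horizons under optimal decay]\label{thm:adm}
Let $(M,g)$ be a $\CS^1_\tau$-Asymptotically Flat $3$-manifold, $\tau>1/2$, with nonnegative scalar curvature and outermost minimal boundary. Then
\[
\sqrt{\frac{|\partial M|}{16\pi}}\le\madm ,
\]
and equality holds if and only if $(M,g)$ is a Schwarzschild manifold
\begin{equation}\label{eq:schw}
\Big(\R^3\smallsetminus\{|x|<\ma/2\},\ \big(1+\tfrac{\ma}{2|x|}\big)^4\delta\Big),\qquad \ma>0 .
\end{equation}
\end{theorem}

We obtain Theorem \ref{thm:adm} from a much more general inequality for the mass introduced by Huisken \cite{Hui}, which is defined on any noncompact $3$-manifold.

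\begin{definition}[Isoperimetric mass]
The Isoperimetric mass of $(M,g)$ is
\[
\miso=\sup_{(\Omega_j)}\limsup_{j\to+\infty}\frac{2}{|\partial\Omega_j|}\bigg(|\Omega_j|-\frac{|\partial\Omega_j|^{3/2}}{6\sqrt\pi}\bigg),
\]
where $(\Omega_j)$ ranges over the exhaustions of $M$ by bounded domains with $\CS^{1,\alpha}$-boundary. Here $\partial\Omega_j$ does not include $\partial M$.
\end{definition}

Building on \cite{JL}, it is shown in \cite[Theorem 1.4]{BFM} that $\miso=\madm$ in the setting of Theorem \ref{thm:adm}. Beyond that setting, \cite[Theorem 1.3]{BFM} gives $|N|\le16\pi\miso^2$ for each component $N$ of the horizon, provided $M$ is \emph{strongly $1$-nonparabolic}, meaning that it carries a proper weak IMCF. This is the case under a Euclidean isoperimetric inequality \cite{Xu}. Very recently, Fogagnolo, Gatti and Pluda \cite[Theorem 1.3]{FGP} extended the inequality to continuous metrics satisfying a Euclidean isoperimetric inequality, again for a connected horizon. Our main result removes both the connectedness and the condition at infinity, for smooth metrics.

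\begin{theorem}[Isoperimetric Riemannian Penrose Inequality]\label{thm:main}
Let $(M,g)$ be a $3$-manifold with nonnegative scalar curvature and outermost minimal boundary, possibly disconnected. Then
\begin{equation}\label{eq:main}
\sqrt{\frac{|\partial M|}{16\pi}}\le\miso ,
\end{equation}
and equality holds if and only if $(M,g)$ is isometric to \eqref{eq:schw} with $\ma=\miso$.
\end{theorem}

In \cite{BFM} the word outermost only excludes minimal surfaces homologous to $\partial M$. The proof of \cite[Lemma 2.11]{BFM} shows that, under the assumptions of that paper, all the others are then excluded too. To our knowledge, \eqref{eq:main} is new for disconnected horizons already when $g$ is $\CS^0$-asymptotic to the Euclidean metric.

The inequality has a version for trapped boundaries. Let $\A(M)$ be the infimum of the areas of the closed surfaces enclosing $\partial M$. Mean curvatures are computed with the normal pointing towards infinity.

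\begin{theorem}\label{thm:trapped}
Let $(M,g)$ be a $3$-manifold with nonnegative scalar curvature, whose boundary has mean curvature $\HH\le0$. If $H_2(M,\partial M;\R)$ is finite dimensional, then $\sqrt{\A(M)/16\pi}\le\miso$.
\end{theorem}

Benatti and Fogagnolo \cite{BF} recently identified $\miso$ with the mass $\ma_{\mathrm{MY}}$ of Mazurowski and Yao \cite{MY}, and deduced a Penrose Inequality for single components in Asymptotically Schwarzschildian manifolds. Theorem \ref{thm:main} upgrades it as follows.

\begin{corollary}\label{cor:c0}
Let $(M,g)$ be as in Theorem \ref{thm:main}. If $g-\delta=O(|x|^{-\tau})$ in a chart at infinity, with $\tau>1/2$, then $\sqrt{|\partial M|/16\pi}\le\ma_{\mathrm{MY}}$. If $g=(1+2\ma/|x|)\delta+o(|x|^{-1})$ for some $\ma\in\R$, then $\sqrt{|\partial M|/16\pi}\le\ma$. In both cases equality holds only for Schwarzschild manifolds.
\end{corollary}

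We deform $g$ by the discrete scheme from which Bray \cite{Bra} constructs his flow, and we stop when the horizon becomes connected. Passing from the conformal flow to the IMCF at that moment is an idea of Khuri, Weinstein and Yamada \cite{KWY}. Those works rely on the asymptotic chart to follow the mass and to control the horizon at large times. Three new ingredients take its place.

The first is Proposition \ref{prop:comparison}. If $\phi$ is a harmonic function that tends to $1$ in a weak sense and has flux $-4\pi a$, then $\miso+2a$ bounds the Hawking masses of connected outward minimising surfaces for the metric $\phi^4g$. For $\phi=1$ and a proper flow, this is the content of the Asymptotic Comparison Lemma of \cite{BFM}. The second is Lemma \ref{lem:radius}, which extracts all that we need from the IMCF without knowing that it is proper. The third is Proposition \ref{prop:gap}: as long as the horizon is disconnected, Bray's mass-capacity inequality holds along the scheme with a uniform gap. Each step then consumes a definite amount of mass, so the components must merge. No limit flow has to be constructed, and the Penrose Inequality for multiple horizons is not used as an input.

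\subsection*{Perspectives}
We do not treat continuous metrics, so Theorem \ref{thm:main} does not contain \cite[Theorem 1.3]{FGP}. A common generalisation would require a weak notion of nonnegative scalar curvature that survives conformal changes and doubling. We also leave open whether a finite Isoperimetric mass forces the IMCF to be proper, and whether the homological assumption in Theorem \ref{thm:trapped} can be dropped.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} draws analytic and geometric consequences from the finiteness of $\miso$. Section \ref{sec:hawking} contains the bound for the Hawking mass. The conformal scheme is studied in Section \ref{sec:scheme}, and the main results are proved in Section \ref{sec:proofs}. The Appendix shows that stable surfaces of finite area are compact.

\section{Manifolds of finite Isoperimetric mass}\label{sec:prelim}

We write $\Sc$ for the scalar curvature and $\KK$ for the Gauss curvature of a surface. We attach a collar to $\partial M$, and call \emph{enclosure} a set $F$ of finite volume and finite perimeter that contains the collar. The perimeter $|\partial F|$ includes the part of $\partial F$ lying on $\partial M$. The collar itself is the \emph{trivial} enclosure. By completeness and the coarea formula, every enclosure is approximated in volume and perimeter by bounded ones. Hence $\A(M)$ is the infimum of the perimeters of enclosures. An enclosure is \emph{outward minimising} if no larger one has smaller perimeter.

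\begin{definition}
A $3$-manifold is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\Sc\ge0$;
\item[(A2)] it has infinite volume, and $|F|\le C(1+|\partial F|)^{3/2}$ for every enclosure $F$;
\item[(A3)] every closed, connected, two-sided surface in its interior separates it.
\end{enumerate}
\end{definition}

Condition (A2) is preserved by bi-Lipschitz changes of the metric and by modifications of a compact part of the manifold. It implies $\A>0$, because a minimising sequence has bounded volume and so subconverges to an enclosure. Condition (A3) says that no closed two-sided surface meets a loop with nonzero intersection number. In particular, it passes to subdomains.

\subsection{Isoperimetric and isocapacitary inequalities}

Let $\D$ be the space of bounded, locally Lipschitz functions $f$ such that
\[
\E(f)=\frac1{4\pi}\int|\nabla f|^2<+\infty\qquad\text{and}\qquad|\{|f|>t\}|<+\infty\quad\text{for all }t>0 .
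\]
Compactly supported functions are dense in $\D$ with respect to $\E$. Indeed, $f-\max\{-t,\min\{f,t\}\}$ converges to $f$ in energy as $t\to0^+$ and vanishes outside a set of finite volume. One can then multiply it by cut-off functions with arbitrarily small gradient.

For $m>0$, we say that $(M,g)$ satisfies $(\mathrm I_m)$ if there are a compact set $U_0$ and a constant $C$ such that
\begin{equation}\tag{$\mathrm I_m$}
|\{f\ge1\}|\le\frac{4\pi}{3}\E(f)^3+4\pi m\,\E(f)^2+C(1+\E(f))
\end{equation}
for all $f\in\D$ with $f\ge1$ on $U_0$. This is essentially an upper bound for Jauregui's isocapacitary mass \cite{Jau}. It follows from a bound on $\miso$ by a classical argument of Maz'ya \cite{Maz}.

\begin{lemma}\label{lem:iso}
If $\max\{\miso,0\}<m<+\infty$, then $(M,g)$ satisfies \textup{(A2)} and $(\mathrm I_m)$.
\end{lemma}

\begin{proof}
A manifold of finite volume is exhausted by domains whose perimeters tend to zero, and so has $\miso=+\infty$. Hence the volume is infinite. Set $v(\rho)=\frac{4\pi}3\rho^3+2\pi m\rho^2$. There is a compact set $U_0$ such that
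\[
|F|\le v\big(\sqrt{|\partial F|/4\pi}\big)\qquad\text{for every enclosure }F\supset U_0 .
\]
Otherwise we could approximate the violating sets by smooth domains, joining components by thin tubes, and select inductively an exhaustion showing that $\miso\ge m$. Replacing $F$ with $F\cup U_0$ gives (A2).

To prove $(\mathrm I_m)$ we may assume $0\le f\le1$. Write $V(t)=|\{f>t\}|=v(\rho(t))$ and $|\{f=1\}|=v(\rho_1)$. By the coarea formula and H\"older's inequality, $(4\pi\rho(t)^2)^2\le-V'(t)\int_{\{f=t\}}|\nabla f|$ for almost every $t\in(0,1)$. Another application of H\"older's inequality yields
\[
1\le4\pi\E(f)\int_{\rho_1}^{+\infty}\frac{v'(\rho)}{(4\pi\rho^2)^2}\dd\rho=\E(f)\Big(\frac1{\rho_1}+\frac m{2\rho_1^2}\Big).
\]
Thus $\rho_1\le\E(f)+m/2$, and it remains to expand $v(\E(f)+m/2)$.
\end{proof}

Assume now (A2) and $(\mathrm I_m)$. Taking the maximum with a fixed cut-off function, we find $|\{f\ge1\}|\le C(1+\E(f))^3$ for every $f\in\D$. Given a smooth bounded enclosure $\Omega$, let $u_\Omega$ be its \emph{capacitary potential}. This is the increasing limit of the functions that equal $1$ on $\Omega$, vanish on the boundary of a large domain, and are harmonic in between. Their energies decrease, so the last inequality gives $u_\Omega\in\D$. We have $0<u_\Omega\le1$, and $u_\Omega$ increases with $\Omega$. Set $\cp(\Omega)=\E(u_\Omega)$. Harmonicity and density give
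\begin{equation}\label{eq:flux}
\int\langle\nabla u_\Omega,\nabla f\rangle=4\pi\cp(\Omega)\qquad\text{for all }f\in\D\text{ with }f=1\text{ on }\Omega .
\end{equation}
The choice $f=\min\{u_\Omega/t,1\}$ shows that $\E(f)=\cp(\Omega)/t$. Therefore
\begin{equation}\label{eq:weakL3}
|\{u_\Omega\ge t\}|\le C\big(1+\cp(\Omega)/t\big)^3,\qquad
\int_Fu_\Omega\le C_\Omega|F|^{2/3},\qquad\int_Fu_\Omega^2\le C_\Omega|F|^{1/3},
\end{equation}
for $t\in(0,1]$ and every measurable set $F$.

\begin{definition}\label{def:factor}
A \emph{harmonic factor} is a finite sum $\phi=1+\sum_ib_iu_{\Omega_i}$, $b_i\in\R$, which is bounded below by a positive constant outside a compact set. Its \emph{coefficient} is $a(\phi)=\sum_ib_i\cp(\Omega_i)$.
\end{definition}

In an Asymptotically Flat manifold, one would have $\phi=1+a(\phi)/|x|+o(|x|^{-1})$.

\subsection{Minimising hulls and topology}

Condition (A2) says nothing about small volumes, so a minimiser of the perimeter might have thin unbounded parts. The sign of the scalar curvature rules this out. We allow a prescribed mean curvature, as in Gromov's $\mu$-bubbles \cite{Gro}.

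\begin{lemma}\label{lem:hull}
Let $N$ be admissible and let $U$ be a smooth bounded enclosure, possibly the trivial one. Let $h\ge0$ be smooth and compactly supported, with $\HH_{\partial U}\le h$. The functional $|\partial F|-\int_Fh$ has a minimiser among the enclosures containing $U$. Every minimiser $F$ has the following properties.
\begin{enumerate}
\item Each component of $F$ is bounded and has smooth connected boundary, on which $\HH=h$ and
\begin{equation}\label{eq:stab}
\int|\nabla\eta|^2+\KK\eta^2\ge\int\Big(\frac\Sc2-|\nabla h|\Big)\eta^2\qquad\text{for all }\eta .
\end{equation}
\item The union $D$ of the components of $F$ that meet $U$ is outward minimising. If $h=0$, then $D=F$.
\end{enumerate}
\end{lemma}

\begin{proof}
A minimising sequence has bounded perimeter, hence bounded volume by (A2). Since $h$ has compact support, any $L^1_{\mathrm{loc}}$-limit $F$ is a minimiser. By the regularity theory and the strong maximum principle, $\partial F$ is smooth and properly embedded with $\HH=h$, and each of its components either avoids $\partial U$ or is a component of $\partial U$. Outward variations and the Gauss equation give \eqref{eq:stab} for compactly supported $\eta\ge0$, hence for all compactly supported $\eta$.

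Suppose that a component of $\partial F$ is noncompact. It is complete, and by \cite[Theorem 1]{FCS} its stability operator has a positive solution $\zeta$. Outside the support of $h$ we have $-\Delta\zeta+\KK\zeta\ge0$. Lemma \ref{lem:area} then says that the area is infinite, which is absurd.

Each component $S$ of $\partial F$ is thus closed. By (A3), and since $N$ has one end, $S$ is the boundary of a bounded connected region $B_S$. If $B_S\not\subset F$, passing to $F\cup B_S$ would erase a component of $\partial F$ without decreasing $\int_Fh$. Hence $B_S\subset F$, and $B_S$ is a component of $F$. All the components of $F$ arise in this way, because $N$ has infinite volume. This proves (1).

If $G\supset D$ is an enclosure, minimality and $h\ge0$ give
\[
|\partial D|+|\partial(F\smallsetminus D)|=|\partial F|\le|\partial(G\cup F)|\le|\partial G|+|\partial(F\smallsetminus D)| .
\]
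So $D$ is outward minimising. If $h=0$, then $D$ is a competitor, which forces $F=D$.
\end{proof}

The boundary of $D$ has at most as many components as $U$, and the exterior of $D$ is again admissible. If $\Sc>0$ and $h=0$, then \eqref{eq:stab} shows that $\lambda_1(-\Delta+\KK)>0$ on the components of $\partial D$. They are therefore spheres, by the Gauss--Bonnet Theorem.

\begin{corollary}\label{cor:barrier}
Let $N$ be admissible and $\eps>0$. Every compact set is contained in a bounded outward minimising enclosure $D$ whose boundary is smooth and connected, with $\HH\ge0$ and $\lambda_1(-\Delta+\KK)\ge-\eps$.
\end{corollary}

\begin{proof}
Take $U$ large and connected. By completeness, there is a compactly supported $h\ge0$ with $h\ge\HH_{\partial U}$ on $\partial U$ and $|\nabla h|\le\eps$. Apply Lemma \ref{lem:hull}.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $N$ have $\Sc\ge0$ and $\HH_{\partial N}\le0$. If \textup{(A3)} fails, the interior of $N$ contains a closed, connected, two-sided minimal surface that does not separate.
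\end{lemma}

\begin{proof}
Take a closed two-sided surface and a loop meeting it once. Let $\omega$ be a closed $2$-form dual to the loop, with compact support in the interior of $N$. Minimise the mass among the integer rectifiable $2$-cycles $T$ in $N$ with $T(\omega)=1$. This class is closed under local weak convergence with bounded mass, and under the addition of compactly supported boundaries. Hence a minimiser exists and is locally area minimising. Its support is a smooth, properly embedded, oriented, stable minimal surface of finite area. By the maximum principle, a component touching $\partial N$ is a component of $\partial N$. All the components are compact by Lemma \ref{lem:area}, as in the previous proof. One of them has $\int\omega\ne0$, and it is the required surface.
\end{proof}

Cutting $N$ along such a surface leaves it connected and adds two minimal boundary components, so the operation can be repeated. The surfaces obtained in this way are disjoint and have connected complement. Each of them is therefore crossed once by a loop that avoids the others. It follows that their classes in $H_2(N,\partial N;\R)$ are linearly independent.

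\subsection{Gluing and filling}

We recall two known constructions. The first follows from \cite[Theorem 5]{BMN}, after a small perturbation that makes the inequality between the mean curvatures strict; see also \cite{BH}.

\begin{lemma}\label{lem:glue}
Glue two manifolds with $\Sc>c$ along an isometry between compact boundary components. Suppose that the sum of the two mean curvatures, each computed with the normal leaving its own side, is nonnegative. Then the resulting metric is a uniform limit of smooth metrics with $\Sc>c$ that agree with it outside arbitrarily small neighbourhoods of the seam.
\end{lemma}

The second is obtained by attaching a hemisphere, through Lemma \ref{lem:glue}, to the round end of the collar of Mantoulidis and Schoen \cite[Section 1]{MS}.

\begin{lemma}\label{lem:fill}
Every metric on $\mathbb S^2$ with $\lambda_1(-\Delta+\KK)>0$ is induced on the boundary of a $3$-ball with $\Sc>0$ and minimal boundary.
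\end{lemma}

\section{The Hawking mass and harmonic conformal changes}\label{sec:hawking}

The goal of this section is to bound the Hawking mass
\[
\ma_H(\Sigma)=\sqrt{\frac{|\Sigma|}{16\pi}}\Big(1-\frac1{16\pi}\int_\Sigma\HH^2\Big)
\]
in any admissible manifold whose end is harmonically conformal to that of $M$. Throughout the section, $(N,\gamma)$ is admissible, $\partial N$ is connected with $\int_{\partial N}\HH^2\le16\pi$, and
\begin{equation}\label{eq:mu}
\mu=\sqrt{\frac{\A(N)}{16\pi}}\Big(1-\frac1{16\pi}\int_{\partial N}\HH^2\Big).
\end{equation}

\subsection{A substitute for the proper Inverse Mean Curvature Flow}

We first list what we use from \cite[Sections 1 and 3--5]{HI}. Let $N'$ satisfy (A3), have connected boundary, and admit a proper subsolution of the IMCF outside a compact set. Then there is a proper, locally Lipschitz weak solution $w\ge0$ of $\operatorname{div}(\nabla w/|\nabla w|)=|\nabla w|$ with $w=0$ on $\partial N'$. Setting $\Sigma_t=\partial\{w\le t\}$, the following hold.
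\begin{enumerate}
\item[(W1)] On a compact set, $|\nabla w|$ is bounded in terms of the geometry of a neighbourhood of that set.
\item[(W2)] The sets $\{w\le t\}$ are connected and outward minimising. The surfaces $\Sigma_t$ are of class $\CS^{1,\alpha}\cap W^{2,2}$ and have area $e^t\A(N')$. Moreover, $\HH=|\nabla w|$ on almost every $\Sigma_t$, and $\int_{\Sigma_0}\HH^2\le\int_{\partial N'}\HH^2$.
\item[(W3)] The surfaces $\Sigma_t$ are connected, and
\[
\ma_H(\Sigma_t)\ge\ma_H(\Sigma_0)+(16\pi)^{-3/2}\int_0^t|\Sigma_s|^{1/2}\int_{\Sigma_s}\Sc\dd\sigma\dd s .
\]
\item[(W4)] There is a vector field $\nu$ with $|\nu|\le1$, $\langle\nu,\nabla w\rangle=|\nabla w|$ and $\operatorname{div}\nu=|\nabla w|$ weakly.
\end{enumerate}
The connectedness in (W3) follows from (A3), since $\{w<t\}$ and $\{w>t\}$ are connected; see \cite[Lemma 4.2]{HI} and \cite[Section 2.1]{BFM}. Property (W4) is also well known. The function $w$ minimises $v\mapsto\int|\nabla v|+v|\nabla w|$, so for every test function $\xi$
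\[
-\int_{\{\nabla w\neq0\}}\Big\langle\frac{\nabla w}{|\nabla w|},\nabla\xi\Big\rangle-\int\xi|\nabla w|\le\int_{\{\nabla w=0\}}|\nabla\xi| ,
\]
and the Hahn--Banach Theorem provides $\nu$ on $\{\nabla w=0\}$.

We run this flow on approximations of $N$ and keep only the information that passes to the limit. The function $r$ below plays the role of the area radius. We do not claim that it is proper.

\begin{lemma}\label{lem:radius}
There exist a locally Lipschitz function $r$ on $N$ with $\inf r>0$, a vector field $X$ with $|X|\le r^{-2}$, and $s_0>0$, such that
\begin{enumerate}
\item $|\{r<s\}|\le Cs^3$ for $s\ge s_0$;
\item $\int\langle X,\nabla f\rangle=-4\pi c$ for every $f\in\D$ equal to a constant $c$ near $\partial N$;
\item $\int_{\{s_1<r<s_2\}}|\nabla r|^2\le4\pi\int_{s_1}^{s_2}(s^2-\mu s)\dd s$ for $s_0\le s_1<s_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the approximating manifolds.} Corollary \ref{cor:barrier} gives an exhaustion $(D_j)$ whose boundaries $S_j$ are connected, have $\HH\ge0$, and carry functions $\zeta_j>0$ with $-\Delta\zeta_j+\KK\zeta_j\ge-\zeta_j/(4j)$. Attach to $D_j$ the end $S_j\times[0,+\infty)$ with the metric
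\[
\beta(t)^2\gamma|_{S_j}+\zeta_j^2\dd t^2,\qquad\beta(t)=\sqrt{1+b_j^2t^2} .
\]
Its boundary is totally geodesic. Its scalar curvature is
\[
\frac2{\beta^2}\Big(\KK-\frac{\Delta\zeta_j}{\zeta_j}\Big)-\frac1{\zeta_j^2}\Big(\frac{4\beta''}\beta+\frac{2\beta'^2}{\beta^2}\Big)\ge-\frac1{2j}-\frac{6b_j^2}{\min\zeta_j^2},
\]
which exceeds $-1/j$ if $b_j>0$ is small. By Lemma \ref{lem:glue} we obtain a smooth manifold $N_j$ with $\Sc>-1/j$, changing the metric only near $S_j$ and by a factor $1+o(1)$.

The unit field $\zeta_j^{-1}\partial_t$ has nonnegative divergence and is normal to $S_j$. Hence every bounded enclosure $F$ of $N_j$ satisfies
\begin{equation}\label{eq:retract}
|\partial(F\cap D_j)|_N\le(1+o(1))\,|\partial F|_{N_j}.
\end{equation}
In particular, $(1-o(1))\A(N)\le\A(N_j)\le|\partial N|$. The manifold $N_j$ is diffeomorphic to a neighbourhood of $D_j$ in $N$, so it satisfies (A3). For large $t$, the function $\log t$ is a subsolution, since its level sets have $\HH=2\beta'/(\beta\zeta_j)\ge1/(t\zeta_j)=|\nabla\log t|$.

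\emph{Step 2: the estimates.} Let $w_j$ and $\nu_j$ be given by (W1)--(W4) on $N_j$, and put
\[
r_j=\sqrt{\A(N_j)/4\pi}\;e^{w_j/2},\qquad X_j=r_j^{-2}\nu_j .
\]
Fix $s_0>\sqrt{|\partial N|/4\pi}$. For almost every $s\ge s_0$, the surface $\{r_j=s\}$ has area $4\pi s^2$. By (W2) and (W3), its Hawking mass $\ma_H$ is at least $\mu-o(1)-s^3/(12j)$. H\"older's inequality gives
\begin{equation}\label{eq:levelenergy}
\int_{\{r_j=s\}}|\nabla r_j|=\frac s2\int_{\{r_j=s\}}\HH\le4\pi s^2\sqrt{1-\frac{2\ma_H}s}\le4\pi(s^2-\mu s)+o(1),
\end{equation}
locally uniformly in $s$.

By (W4), $\operatorname{div}X_j=0$. So $\int\langle X_j,\nabla f\rangle$ takes the same value for all compactly supported $f$ equal to $1$ near $\partial N$. Choosing for $f$ a function of $r_j$ and using the coarea formula, we see that this value is $-4\pi$. Finally, (A2) and \eqref{eq:retract} give $|\{r_j<s\}\cap D_j|\le Cs^3$ for $s\ge s_0$.

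\emph{Step 3: the limit.} By (W1), a subsequence of $(r_j)$ converges locally uniformly to a locally Lipschitz function $r\ge\sqrt{\A(N)/4\pi}$. Along a further subsequence, $X_j$ converges locally weakly-$*$ to a field $X$ with $|X|\le r^{-2}$. Fatou's Lemma gives (1), which in turn implies $X\in L^2$. Identity (2) passes to the limit for compactly supported $f$, and extends to $\D$ by density. Inequality (3) follows from \eqref{eq:levelenergy}, the coarea formula, and the lower semicontinuity of the energy applied to $\max\{s_1,\min\{r_j,s_2\}\}$.
\end{proof}

\subsection{An asymptotic comparison in the conformal class}

In the next proof we estimate the capacity of the sublevel sets of $r$ by testing with a function of $r$, as Bray and Miao do in \cite{BM}. The main point is to compute the average of the conformal factor on these sets, although no pointwise expansion is available.

\begin{proposition}\label{prop:comparison}
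Let $(M,g)$ satisfy \textup{(A2)} and $(\mathrm I_m)$, and let $\phi$ be a harmonic factor on $M$. Suppose that $(N,\gamma)$ and $(M,\phi^4g)$ are isometric outside compact sets. Then
\[
\mu\le m+2a(\phi).
\]
\end{proposition}

\begin{proof}
Write $a=a(\phi)$, and identify the two ends. We enlarge $s_0$ so that $\{r\ge s_0\}$ lies in the common end and avoids $U_0$ and the sets $\Omega_i$ that define $\phi$. Functions that are constant on $\{r\le s_0\}$ can then be regarded as functions on either manifold. Set $E_s=\{s_0<r<s\}$. Norms and integrals refer to $\gamma$ unless $g$ is indicated.

Let $\psi=1-1/\phi$. Since $\phi^2\dd\psi=\dd\phi$, identity \eqref{eq:flux} gives
\begin{equation}\label{eq:fluxpsi}
\int\langle\nabla\psi,\nabla f\rangle=\int\langle\nabla\phi,\nabla f\rangle_g\dd V_g=4\pi ac
\end{equation}
for every $f\in\D$ equal to a constant $c$ on $\{r\le s_0\}$. By \eqref{eq:weakL3} and Lemma \ref{lem:radius}(1),
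\begin{equation}\label{eq:psisize}
\int_{E_s}|\psi|\le Cs^2,\qquad\int_{E_s}\psi^2\le Cs .
\end{equation}

\emph{Step 1: an upper bound for the volume.} For $s>s_0$, let $f=\min\{1,s/r\}$. By Lemma \ref{lem:radius}, $f\in\D$ and
\[
\E_\gamma(f)\le\int_s^{+\infty}\frac{s^2}{x^4}(x^2-\mu x)\dd x=s-\frac\mu2 .
\]
Set $q=1-f$ and $\tilde f=1-\phi q\in\D$. We have $|\nabla(\phi q)|_g^2=\phi^2|\nabla q|_g^2+\langle\nabla\phi,\nabla(\phi q^2)\rangle_g$. Applying \eqref{eq:fluxpsi} to $1-\phi q^2$, we find
\[
\E_g(\tilde f)=\E_\gamma(f)-a\le s-\frac\mu2-a .
\]
Since $\tilde f=1$ on $E_s\cup U_0$, inequality $(\mathrm I_m)$ bounds $|E_s|_g$. Moreover, $\dd V_g=(1-\psi)^6\dd V_\gamma\ge(1-6\psi)\dd V_\gamma$. Hence
\begin{equation}\label{eq:volup}
|E_s|\le\frac{4\pi}3s^3+2\pi(2m-\mu-2a)s^2+6\int_{E_s}\psi+O(s).
\end{equation}

\emph{Step 2: a nonnegative defect.} Define
\[
\Theta=r^2\langle X,\nabla r\rangle,\qquad Y=\nabla r-r^2X,\qquad Q=|\nabla r|^2-2\Theta+1 .
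\]
From $|r^2X|\le1$ we get $Q\ge|Y|^2$ and $Q\ge(1-\Theta)^2$. Lemma \ref{lem:radius}(2), applied to $\frac13(s^3-\max\{r,s_0\}^3)_+$, gives $\int_{E_s}\Theta=\frac{4\pi}3(s^3-s_0^3)$. Combining this with Lemma \ref{lem:radius}(3) and \eqref{eq:volup}, we obtain
\begin{equation}\label{eq:defect}
\begin{split}
0\le\int_{E_s}Q&\le|E_s|-\frac{4\pi}3s^3-2\pi\mu s^2+O(1)\\
&\le4\pi(m-\mu-a)s^2+6\int_{E_s}\psi+O(s).
\end{split}
\end{equation}
In particular, by \eqref{eq:psisize},
\begin{equation}\label{eq:Qsize}
\int_{E_s}|Y|^2+(1-\Theta)^2\le Cs^2 .
\end{equation}

\emph{Step 3: the average of $\psi$.} In view of \eqref{eq:defect}, it suffices to prove that
\begin{equation}\label{eq:average}
\int_{E_s}\psi=2\pi as^2+o(s^2).
\end{equation}
By \eqref{eq:psisize} and \eqref{eq:Qsize}, $\int_{E_s}\psi(1-\Theta)=O(s^{3/2})$. So we may replace $\psi$ with $\psi\Theta$. Let
\[
G(x)=\tfrac13\big(\min\{x,s\}^3-s_0^3\big)_+,\qquad\Gamma(x)=\int_x^{+\infty}\frac{G(y)}{y^2}\dd y .
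\]
The functions $\psi G(r)$ and $\Gamma(r)$ belong to $\D$. On $\{r\le s_0\}$, the first vanishes and the second equals $\Gamma(s_0)=s^2/2+O(1)$. Apply Lemma \ref{lem:radius}(2) to $\psi G(r)$, and then substitute $X=r^{-2}(\nabla r-Y)$. This gives
\[
\int_{E_s}\psi\Theta=-\int G(r)\langle X,\nabla\psi\rangle=\int\langle\nabla\Gamma(r),\nabla\psi\rangle+\int\frac{G(r)}{r^2}\langle Y,\nabla\psi\rangle .
\]
By \eqref{eq:fluxpsi}, the first term on the right equals $2\pi as^2+O(1)$. We split the second over the sets $\{\rho<r\le2\rho\}$, where $\rho=2^is_0$, $i\ge0$. Let $e(\rho)=\|\nabla\psi\|_{L^2(\{r>\rho\})}$, which tends to zero as $\rho\to+\infty$. By \eqref{eq:Qsize}, the second term is bounded in absolute value by
\[
C\sum_\rho\frac{\min\{\rho,s\}^3}{\rho}\,e(\rho)=Cs^2\sum_\rho\min\Big\{\frac{\rho^2}{s^2},\frac s\rho\Big\}e(\rho)=o(s^2).
\]
This proves \eqref{eq:average}. Dividing \eqref{eq:defect} by $s^2$ and letting $s\to+\infty$, we get $0\le4\pi(m-\mu+2a)$.
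\end{proof}

\section{Merging the horizons}\label{sec:scheme}

In this section $(M,g)$ is admissible, satisfies $(\mathrm I_m)$, and has $\Sc>0$ and $\HH_{\partial M}\le0$. We denote by $\ell$ the number of components of $\partial M$, and by $u$ the capacitary potential of the trivial enclosure. Recall that the metric $\phi^4g$ has scalar curvature $\phi^{-5}(\Sc\phi-8\Delta\phi)$, and that it gives a surface the mean curvature $\phi^{-2}(\HH+4\partial_\nu\log\phi)$.

\subsection{Bray's discrete scheme}

Fix $\eps\in(0,1/3)$ and set $\lambda_k=(1+\eps)^k$. Up to normalisation, the following construction is the one in \cite{Bra}. Let $\phi_0=1$, and let $\Omega_0$ be an enclosure of least perimeter, given by Lemma \ref{lem:hull}.

Suppose that we have defined $\phi_k$ and $\Omega_k$, with $\Sigma_k=\partial\Omega_k$ minimal for $g_k=\phi_k^4g$. Let $M_k$ be the closure of the exterior of $\Omega_k$. Let $u_k=u_{\Omega_k}$ and $c_k=\cp(\Omega_k)$, both computed with respect to $g$. Define
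\begin{equation}\label{eq:scheme}
\phi_{k+1}=(1+\eps)\phi_k-\eps(1-u_k).
\end{equation}
By induction, $\phi_{k+1}=1+\eps\sum_{i\le k}\lambda_{k-i}u_i$. This is a harmonic factor, which is smooth and harmonic on $M_k$. Hence $(M_k,g_{k+1})$ is admissible and has $\Sc>0$. Its boundary has $\HH\le0$, because $u_k=1$ and $\partial_\nu u_k\le0$ on $\Sigma_k$. Lemma \ref{lem:hull} then provides $\Omega_{k+1}$, of least $g_{k+1}$-perimeter among the enclosures containing $\Omega_k$.

Each $\Sigma_k$ is a union of at most $\ell$ spheres, one for each component of $\Omega_k$. We write $A_k=|\Sigma_k|_{g_k}$ and $a_k=a(\phi_k)\ge0$. Since $u\le u_k\le1$, we have
\begin{equation}\label{eq:bounds}
1+(\lambda_k-1)u\le\phi_k\le\lambda_k,\qquad\phi_k\le\phi_{k+1},\qquad a_{k+1}=(1+\eps)a_k+\eps c_k .
\end{equation}

\begin{lemma}\label{lem:global}
The set $\Omega_k$ has least $g_k$-perimeter among all the enclosures of $M$. In particular, $A_k\le\lambda_k^4\A(M)$.
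\end{lemma}

\begin{proof}
We argue by induction. On $\overline\Omega_k$ we have $g_{k+1}=(1+\eps)^4g_k$. So any enclosure $F$ satisfies $|\partial(F\cap\Omega_k)|_{g_{k+1}}\ge|\Sigma_k|_{g_{k+1}}$. The submodularity of the perimeter then gives $|\partial F|_{g_{k+1}}\ge|\partial(F\cup\Omega_k)|_{g_{k+1}}\ge A_{k+1}$.
\end{proof}

\subsection{A gap in the mass-capacity inequality}

In the Asymptotically Flat case, the mass of $g_k$ would be $m+2a_k$, and the $g_k$-capacity of $\Sigma_k$ is $c_k+a_k$. The next statement is thus a strict form of the mass-capacity inequality \cite[Theorem 9]{Bra}. As in that result, the proof starts from the reflection of Bunting and Masood-ul-Alam \cite{BMA}. The gap comes from the handles that a disconnected horizon creates in the double.

For each pair of distinct components of $\partial M$, fix once and for all an embedded tube $\mathcal T\cong\overline B{}^2\times[0,1]$ with one end on each of them. Let $p:\mathcal T\to\overline B{}^2$ be the projection.

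\begin{proposition}\label{prop:gap}
There is $\kappa>0$ such that
\begin{equation}\label{eq:gap}
m+a_k-c_k\ge\kappa\lambda_k^2\qquad\text{whenever }\Sigma_k\text{ is disconnected}.
\end{equation}
It depends only on $\ell$, on a Lipschitz bound for the maps $p$, and on a positive lower bound for $u$ on the tubes.
\end{proposition}

\begin{proof}
\emph{Step 1: the double.} For $\theta\in(0,1)$, consider on $M_k$ the harmonic functions
\[
\phi_\pm=\frac{\phi_k\pm\theta(1-u_k)}{1+\theta}.
\]
Both are bounded above and below by positive constants. By \eqref{eq:bounds},
\begin{equation}\label{eq:lower}
\phi_+\ge\tfrac12\phi_k,\qquad\phi_k\ge\lambda_ku,\qquad\phi_\pm\ge\tfrac12(\phi_k-1+u_k)\ge\tfrac12\lambda_ku .
\end{equation}
The function $\phi_+$ is a harmonic factor with coefficient $(a_k-\theta c_k)/(1+\theta)$. The manifolds $M_\pm=(M_k,\phi_\pm^4g)$ are admissible and have $\Sc>0$. They induce the same metric on $\Sigma_k$, and their mean curvatures there are opposite, because $\Sigma_k$ is $g_k$-minimal. Glue them into a two-ended manifold $(\hat M,\hat g)$.

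By (A3), every closed two-sided surface in $M_\pm$ is homologous to a combination of components of $\Sigma_k$. These components are spheres, so the Mayer--Vietoris sequence shows that they generate $H_2(\hat M;\R)$. Thus $\dim H_2(\hat M;\R)\le\ell$.

\emph{Step 2: an exterior region with few boundary components.} Corollary \ref{cor:barrier} gives a large enclosure $D_-$ of $M_-$ whose boundary is connected and has $\HH\ge0$. Discard its exterior. The remaining manifold $M_+\cup D_-$ has one end, and its boundary has $\HH\le0$ with respect to the normal pointing into it. By Lemma \ref{lem:glue}, we smooth $\hat g$ near $\Sigma_k$, keeping $\Sc>0$ and changing areas by a factor at most $2$.

Now cut repeatedly along the surfaces given by Lemma \ref{lem:cut}. Their classes are independent in $H_2(\hat M;\R)$, so (A3) holds after at most $\ell$ cuts. In the resulting admissible manifold, take an enclosure of least perimeter by Lemma \ref{lem:hull}, and let $Z$ be the closure of its exterior. Then $Z$ is admissible, and $\A(Z)=|\partial Z|$. Its boundary consists of at most $2\ell+1$ minimal spheres with $\lambda_1(-\Delta+\KK)>0$.

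\emph{Step 3: we claim that $|\partial Z|\ge c\lambda_k^4$}, where $c>0$ has the dependence stated for $\kappa$. Let $O\subset\hat M$ be the interior of $Z$. Let $S=\partial O$, which is the image of $\partial Z$ in $\hat M$, and let $W=\hat M\smallsetminus\overline O$.

A loop in $O$ has zero intersection number with every component $\Sigma'$ of $\Sigma_k$. Indeed, after a small perturbation, the part of $\Sigma'$ in $Z$ is a surface with boundary on $\partial Z$. Since $H_1(\partial Z)=0$, it can be completed to a cycle by adding a chain in $\partial Z$. Then (A3) for $Z$ applies.

Since $\Omega_k$ is disconnected, one of the tubes $\mathcal T$ joins two different components of $\Omega_k$. For each $y\in\overline B{}^2$, the arc $p^{-1}(y)$ has a subarc in $M_k$ that meets $\Sigma_k$ only at its endpoints, and these lie on different components of $\Sigma_k$. The double of this subarc is a loop in $\hat M$ that crosses one component of $\Sigma_k$ exactly once. It is therefore not contained in $O$. Either it meets $S$, or it lies in $W$, in which case it meets $\Sigma_k\cap W$.

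Consequently, $\overline B{}^2$ is covered by the projections of the parts of $S$ and of $\Sigma_k\cap W$ lying in the two copies of $\mathcal T$. By \eqref{eq:lower},
\begin{equation}\label{eq:tube}
c\lambda_k^4\le|S|_{\hat g}+|\Sigma_k\cap W|_{g_k}.
\end{equation}
On the other hand, $\Omega_k\cup(W\cap M_+)$ is a bounded enclosure of $M$. Its boundary is contained in $(\Sigma_k\smallsetminus W)\cup(S\cap M_+)$. Lemma \ref{lem:global} and \eqref{eq:lower} give
\[
|\Sigma_k\cap W|_{g_k}\le|S\cap M_+|_{g_k}\le16\,|S|_{\hat g}.
\]
Together with \eqref{eq:tube} and $|S|_{\hat g}\le2|\partial Z|$, this proves the claim, with a smaller $c$.

\emph{Step 4: conclusion.} Let $S_*$ be a component of $\partial Z$ of largest area, so that $|S_*|\ge c\lambda_k^4/(2\ell+1)$. Fill in the other components with the balls of Lemma \ref{lem:fill}, and call their union $B$. If $F$ is an enclosure of $S_*$ in $Z\cup B$, then $F\cup B$ encloses $\partial Z$. Hence
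\[
|S_*|+|\partial B|=\A(Z)\le|\partial(F\cup B)|\le|\partial F|+|\partial B| .
\]
After smoothing along $\partial B$ by Lemma \ref{lem:glue}, we obtain an admissible manifold $N$ with connected minimal boundary $S_*$ and $\A(N)\ge|S_*|/2$. Its end is that of $(M,\phi_+^4g)$. Proposition \ref{prop:comparison} yields
\[
m+2\,\frac{a_k-\theta c_k}{1+\theta}\ge\sqrt{\frac{c}{32\pi(2\ell+1)}}\;\lambda_k^2 .
\]
Letting $\theta\to1^-$ proves \eqref{eq:gap}.
\end{proof}

\subsection{The end of the scheme}

It remains to check that almost no area is lost before the components merge. We control the loss at each step by the increase in capacity, which makes uniform regularity estimates for the surfaces $\Sigma_k$ unnecessary.

\begin{proposition}\label{prop:end}
There is a first index $n=n(\eps)$ such that $\Sigma_n$ is connected. As $\eps\to0^+$,
\begin{equation}\label{eq:end}
\sqrt{\frac{\A(M)}{16\pi}}\le m-\kappa\,n\eps+o(1).
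\end{equation}
\end{proposition}

\begin{proof}
Set $m_k=m+2a_k>0$. If $\Sigma_k$ is disconnected, \eqref{eq:bounds} and \eqref{eq:gap} give
\[
m_{k+1}=m_k+2\eps(a_k+c_k)\le(1+2\eps)m_k-2\eps\kappa\lambda_k^2 .
\]
Since $1+2\eps\le(1+\eps)^2\le2$, it follows that $m_{k+1}/\lambda_{k+1}^2\le m_k/\lambda_k^2-\kappa\eps$. Hence $n$ exists, and $n\eps\le m/\kappa$. Proposition \ref{prop:comparison}, applied to $(M_n,g_n)$, gives
\begin{equation}\label{eq:last}
\sqrt{\frac{A_n}{16\pi\lambda_n^4}}\le\frac{m_n}{\lambda_n^2}\le m-\kappa\,n\eps .
\end{equation}

Below, $C$ denotes constants independent of $\eps$ and $k$. For $k\le n$ we have $\lambda_k\le e^{m/\kappa}$. So $g\le g_k\le Cg$ and $A_k\le C$. For $k<n$, \eqref{eq:gap} also gives $c_k\le m_k\le C$.

Let $f_k=u_{k+1}-u_k$, so that $0\le f_k\le1$. By \eqref{eq:flux}, $\E(f_k)=c_{k+1}-c_k$. On $\Sigma_{k+1}$ we have $1-u_k=f_k$. Since $\phi_k\ge1$, \eqref{eq:scheme} implies that $\phi_{k+1}^4\ge(1+\eps)^4\phi_k^4(1-4\eps f_k)$ there. Using $|\Sigma_{k+1}|_{g_k}\ge A_k$ and $\phi_k\le\phi_{k+1}$, we obtain
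\begin{equation}\label{eq:loss}
\frac{A_{k+1}}{\lambda_{k+1}^4}\ge\frac{A_k}{\lambda_k^4}-4\eps\int_{\Sigma_{k+1}}f_k\dd\sigma_{g_{k+1}} .
\end{equation}

Fix $\eta\in(0,1)$. For almost every $t>\eta$, we compare $\Omega_{k+1}$ with the enclosure $\Omega_{k+1}\cup\{f_k>t\}$. This shows that the $g_{k+1}$-area of $\Sigma_{k+1}\cap\{f_k>t\}$ is at most that of $\{f_k=t\}\cap M_{k+1}$. Integrate in $t$, and use $f_k\le u_{k+1}$ together with \eqref{eq:weakL3}. For $k\le n-2$ we get
\[
\int_{\Sigma_{k+1}}f_k\dd\sigma_{g_{k+1}}\le C\eta+C\int_{\{u_{k+1}>\eta\}}|\nabla f_k|\le C\eta+C\eta^{-3/2}\sqrt{c_{k+1}-c_k}.
\]
For $k=n-1$, the integral is at most $A_n\le C$. By the Cauchy--Schwarz inequality, $\sum_{k\le n-2}\sqrt{c_{k+1}-c_k}\le C\sqrt n\le C\eps^{-1/2}$. Summing \eqref{eq:loss} and choosing $\eta=\eps^{1/5}$, we conclude that
\[
\frac{A_n}{\lambda_n^4}\ge\A(M)-C\big(\eps+\eta+\eta^{-3/2}\eps^{1/2}\big)\ge\A(M)-C\eps^{1/5}.
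\]
Together with \eqref{eq:last}, this proves \eqref{eq:end}.
\end{proof}

\section{Proof of the Penrose Inequalities}\label{sec:proofs}

We may assume throughout that $\miso<+\infty$. We first remove the strict positivity of the scalar curvature required in Section \ref{sec:scheme}.

\begin{lemma}\label{lem:perturb}
Let $(M,g)$ be admissible, with $\HH_{\partial M}\le0$, and satisfy $(\mathrm I_m)$. There are admissible metrics $g^{(b)}\ge g$, $b\in(0,1)$, with $\Sc>0$ and $\HH_{\partial M}\le0$, that satisfy $(\mathrm I_{m+Cb})$. They converge to $g$ uniformly and in $\CS^\infty_{\mathrm{loc}}$ as $b\to0^+$.
\end{lemma}

\begin{proof}
Take smooth, compactly supported functions $\rho_i\ge0$ whose positivity sets cover $M$. Let $z_i$ solve $-\Delta z_i=\rho_i$ with $z_i=0$ on $\partial M$, and be obtained as the limit of the Dirichlet solutions on an exhaustion. With $u$ the potential of the trivial enclosure, the maximum principle gives $0\le z_i\le C_iu$. Moreover, $\partial_\nu u<0$ on $\partial M$ by Hopf's Lemma. If the numbers $\eps_i>0$ are small enough, the function $z=u/2+\sum\eps_iz_i$ is smooth and satisfies
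\[
0<z\le u,\qquad\Delta z<0,\qquad\partial_\nu z\le0\ \text{ on }\partial M .
\]
Set $g^{(b)}=(1+bz)^4g$. The curvature conditions hold, and energies do not decrease. By \eqref{eq:weakL3}, $|F|_{g^{(b)}}\le|F|+Cb|F|^{2/3}$ for every $F$. This gives $(\mathrm I_{m+Cb})$.
\end{proof}

The constant $\kappa$ of Proposition \ref{prop:gap} can be chosen independently of $m$ and of small $b$. Indeed, on the tubes, the $g^{(b)}$-potential of the trivial enclosure is bounded below by the solution of a Dirichlet problem on a fixed compact domain. That solution depends continuously on $b$.

\begin{proof}[Proof of Theorem \ref{thm:trapped}]
Let $m>\max\{\miso,0\}$, so that (A2) and $(\mathrm I_m)$ hold by Lemma \ref{lem:iso}. Since $H_2(M,\partial M;\R)$ is finite dimensional, finitely many cuts as in Lemma \ref{lem:cut} make $M$ admissible. They preserve $\HH_{\partial M}\le0$, (A2) and $(\mathrm I_m)$, and they do not decrease $\A$. Proposition \ref{prop:end}, applied to $g^{(b)}$, gives $\sqrt{\A(M)/16\pi}\le m+Cb$. Let $b\to0^+$ and then $m\to\max\{\miso,0\}$. As $\A(M)>0$, the statement follows.
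\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The interior of $M$ contains no closed minimal surface. So $M$ is admissible, by Lemmas \ref{lem:iso} and \ref{lem:cut}. For the same reason, Lemma \ref{lem:hull} shows that the trivial enclosure is the only one of least perimeter. Thus $\A(M)=|\partial M|$, and the previous proof, in which no cut is now needed, gives \eqref{eq:main}.

Schwarzschild manifolds achieve equality, because $\miso=\madm$ for them by \cite[Theorem 1.4]{BFM}. Conversely, suppose that equality holds in \eqref{eq:main}.

\emph{The boundary is connected.} Suppose it is not. Choose $m_j\downarrow\miso$. Then choose $b_j\to0$ such that $g^{(b_j)}$ satisfies $(\mathrm I_{m_j+1/j})$. Finally, choose $\eps_j\to0$ such that the error in \eqref{eq:end} for $g^{(b_j)}$ is at most $1/j$. Since $\kappa$ is uniform, \eqref{eq:end} forces $n_j\eps_j\to0$, and so $\lambda_{n_j}\to1$.

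By Lemma \ref{lem:global}, the final sets $F_j=\Omega_{n_j}$ are connected enclosures of least perimeter for continuous metrics $\gamma_j$ with $g\le\gamma_j\le(1+o(1))g$. Hence $|\partial F_j|\to|\partial M|$. By (A2) and the uniqueness of the minimiser, $F_j$ converges in $L^1_{\mathrm{loc}}$ to the trivial enclosure.

On the other hand, $F_j$ joins different components of $\partial M$. So it contains a point $x_j$ at a fixed small distance $2\rho$ from $\partial M$. Comparing $F_j$ with $F_j\smallsetminus B_t(x_j)$ for $t<\rho$ gives the usual density estimate $|F_j\cap B_\rho(x_j)|\ge c>0$, with $c$ independent of $j$. This is a contradiction.

\emph{The metric is Schwarzschild.} We first observe that
\begin{equation}\label{eq:hawkingbound}
\ma_H(\partial F)\le\miso
\end{equation}
for every bounded outward minimising enclosure $F$ with connected boundary of class $\CS^1\cap W^{2,2}$. We may assume that $\ma_H(\partial F)>0$. Approximate $\partial F$ in $\CS^1\cap W^{2,2}$ by smooth surfaces. The quantities \eqref{eq:mu} of their exteriors converge to $\ma_H(\partial F)$, so \eqref{eq:hawkingbound} follows from Proposition \ref{prop:comparison} with $\phi=1$ and $m\downarrow\miso$.

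Given $L>0$, let $D$ be as in Corollary \ref{cor:barrier} and contain the $L$-neighbourhood of $\partial M$. On the union of $D$ with an open collar of $\partial D$, choose a complete metric $g'\ge g$ that equals $g$ on $D$ and is conical at infinity. Let $w$ be the proper weak IMCF of $\partial M$ for $g'$, and set $T=\min_{\partial D}w$. The set $\{w\le0\}$ has least perimeter for $g'$, hence for $g$. It is therefore trivial, and $T>0$.

For $t<T$, the set $\{w\le t\}$ lies in $D$. It is outward minimising for $g$ too, because $D$ is. By (W3) and \eqref{eq:hawkingbound}, $\ma_H(\Sigma_t)=\miso$ for all $t\in[0,T)$. The analysis of the equality case in \cite[Section 8, proof of the Main Theorem, step 2]{HI} only involves the region swept out by the flow. It shows that there are no jumps and that the $\Sigma_t$ are smooth, umbilical and of constant mean curvature. It also shows that $E=\overline{\{w<T\}}$ is isometric to the part of \eqref{eq:schw}, with $\ma=\miso$, enclosed by a centred sphere.

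We claim that $E$ touches $\partial D$. Otherwise $G=\{w\le T\}\cap D$ would be strictly larger than $E$, since $\{w\le T\}$ is a connected $\CS^1$-domain that reaches $\partial D$. As $D$ is outward minimising, $|\partial G|\le|\Sigma_T|_{g'}=|\partial E|$. Thus $G$ would have least perimeter among the enclosures containing $E$, and $|\partial G|=|\partial E|$. Its boundary would be $\CS^{1,1}$ and minimal away from $\partial E$, by \cite[Section 1]{HI}. It would also be connected, by the argument of Lemma \ref{lem:hull}. A portion of $\partial E$ of positive area, on which $\HH>0$, would then have been replaced with a minimal surface of the same area. This gives $\ma_H(\partial G)>\ma_H(\partial E)=\miso$, against \eqref{eq:hawkingbound}.

Hence the normal exponential map of $\partial M$ identifies the $L$-neighbourhood of $\partial M$ with the $L$-neighbourhood of the horizon in \eqref{eq:schw}. Since $L$ is arbitrary, the proof is complete.
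\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adm} and Corollary \ref{cor:c0}]
In the setting of Theorem \ref{thm:adm}, $\madm=\miso$ by \cite[Theorem 1.4]{BFM}. In the two settings of Corollary \ref{cor:c0}, \cite[Theorem 1.1]{BF} and the discussion following it give $\ma_{\mathrm{MY}}=\miso$ and $\ma=\miso$, respectively. Both statements then follow from Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{Stable surfaces of finite area}

The following lemma is in the spirit of \cite[Section 8]{GL}, and the first half of its proof is a variant of an argument of Fischer-Colbrie \cite{FC}. We give the details because we only assume stability outside a compact set, and the scalar curvature may vanish.

\begin{lemma}\label{lem:area}
Let $(S,\gamma)$ be a complete, connected, orientable, noncompact surface without boundary. Suppose that a smooth function $\zeta>0$ satisfies $-\Delta\zeta+\KK\zeta\ge0$ outside a compact set. Then $S$ has infinite area.
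\end{lemma}

\begin{proof}
Outside a compact set, the metric $\tilde\gamma=\zeta^2\gamma$ has curvature
\begin{equation}\label{eq:tildeK}
\tilde\KK=\zeta^{-2}(\KK-\Delta\log\zeta)\ge|\nabla\log\zeta|^2_{\tilde\gamma}.
\end{equation}

We first show that $\tilde\gamma$ is complete. If it is not, there is a divergent minimising $\tilde\gamma$-geodesic of finite length $l$ in the region where \eqref{eq:tildeK} holds. Parametrise it by the remaining length $\rho\in(0,l]$, and let $y=(\log\zeta)'$ along it. The second variation of length gives $\int y^2\eta^2\le\int\eta'^2$ for all $\eta$ compactly supported in $(0,l]$ that vanish at $l$. Take $\eta=\sqrt\rho$ on $[\rho_1,l/2]$, extended linearly to zero on $[\rho_1/2,\rho_1]$ and on $[l/2,l]$. We obtain $\int_{\rho_1}^{l/2}\rho y^2\dd\rho\le\frac14\log(1/\rho_1)+C$. Therefore
\[
|\log\zeta(\rho_1)|\le C+\int_{\rho_1}^{l/2}\Big(\rho y^2+\frac1{4\rho}\Big)\dd\rho\le C+\frac12\log\frac1{\rho_1}.
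\]
The $\gamma$-length $\int_0^l\zeta^{-1}\dd\rho$ of the curve is then finite, against the completeness of $\gamma$.

By Huber's Theorem \cite{Hub}, $S$ has an end $[0,+\infty)\times\mathbb S^1$ on which $\tilde\gamma=e^{2\omega}(\mathrm dt^2+\mathrm d\vartheta^2)$ and \eqref{eq:tildeK} holds. Let $\bar\omega(t)$ and $b(t)$ be the averages of $\omega$ and $\log\zeta$ over $\{t\}\times\mathbb S^1$. The Cohn-Vossen inequality on $[t,+\infty)\times\mathbb S^1$ and \eqref{eq:tildeK} give
\[
\bar\omega'(t)\ge\frac1{2\pi}\int_{[t,+\infty)\times\mathbb S^1}\tilde\KK\dd\sigma_{\tilde\gamma}\ge\int_t^{+\infty}b'^2 .
\]
Integrating, we find $\bar\omega(T)\ge\int_0^Ttb'^2\dd t-C$. On the other hand, $b(T)\le C+\int_1^T(tb'^2+\frac1{4t})\dd t$ for $T\ge1$. Hence $\bar\omega(T)-b(T)\ge-\frac14\log T-C$. By Jensen's inequality, the $\gamma$-area of the end is at least
\[
2\pi\int_1^{+\infty}e^{2(\bar\omega-b)}\dd t\ge c\int_1^{+\infty}t^{-1/2}\dd t=+\infty .\qedhere
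\]
\end{proof}

\begin{thebibliography}{KWY17}
\bibitem[ADM61]{ADM} R. Arnowitt, S. Deser and C. W. Misner, \emph{Coordinate invariance and energy expressions in general relativity}, Phys. Rev. 122 (1961).
\bibitem[BH23]{BH} C. B\"ar and B. Hanke, \emph{Boundary conditions for scalar curvature}, in: Perspectives in Scalar Curvature, Vol. 2, World Scientific, 2023.
\bibitem[Bar86]{Bar} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).
\bibitem[BF26]{BF} L. Benatti and M. Fogagnolo, \emph{An isoperimetric characterization of a new ADM-like mass for $C^0$-asymptotically flat manifolds}, arXiv:2608.27103.
\bibitem[BFM25]{BFM} L. Benatti, M. Fogagnolo and L. Mazzieri, \emph{On the Isoperimetric Riemannian Penrose Inequality}, Comm. Pure Appl. Math. 78 (2025); arXiv:2212.10215.
\bibitem[BZ26]{BZ} Y. Bi and J. Zhu, \emph{Riemannian Penrose inequality in all dimensions}, arXiv:2605.00680.
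\bibitem[Bra01]{Bra} H. L. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. 59 (2001).
\bibitem[BL09]{BL} H. L. Bray and D. A. Lee, \emph{On the Riemannian Penrose inequality in dimensions less than eight}, Duke Math. J. 148 (2009).
\bibitem[BM08]{BM} H. L. Bray and P. Miao, \emph{On the capacity of surfaces in manifolds with nonnegative scalar curvature}, Invent. Math. 172 (2008).
\bibitem[BMN11]{BMN} S. Brendle, F. C. Marques and A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. 185 (2011).
\bibitem[BM87]{BMA} G. L. Bunting and A. K. M. Masood-ul-Alam, \emph{Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Relativity Gravitation 19 (1987).
\bibitem[Chr86]{Chr} P. T. Chru\'sciel, \emph{Boundary conditions at spatial infinity from a Hamiltonian point of view}, in: Topological Properties and Global Structure of Space-Time, Plenum, 1986.
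\bibitem[Fis85]{FC} D. Fischer-Colbrie, \emph{On complete minimal surfaces with finite Morse index in three manifolds}, Invent. Math. 82 (1985).
\bibitem[FS80]{FCS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. 33 (1980).
\bibitem[FGP26]{FGP} M. Fogagnolo, G. Gatti and A. Pluda, \emph{Scalar curvature, Inverse Mean Curvature Flow for continuous metrics and applications}, arXiv:2612.04138.
\bibitem[Gro23]{Gro} M. Gromov, \emph{Four lectures on scalar curvature}, in: Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023.
\bibitem[GL83]{GL} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).
\bibitem[Hub57]{Hub} A. Huber, \emph{On subharmonic functions and differential geometry in the large}, Comment. Math. Helv. 32 (1957).
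\bibitem[Hui06]{Hui} G. Huisken, \emph{An isoperimetric concept for mass and quasilocal mass}, Oberwolfach Rep. 3 (2006).
\bibitem[HI01]{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001).
\bibitem[Jau20]{Jau} J. L. Jauregui, \emph{ADM mass and the capacity-volume deficit at infinity}, Comm. Anal. Geom.; preprint 2020.
\bibitem[JL19]{JL} J. L. Jauregui and D. A. Lee, \emph{Lower semicontinuity of mass under $C^0$ convergence and Huisken's isoperimetric mass}, J. Reine Angew. Math. 756 (2019).
\bibitem[KWY17]{KWY} M. Khuri, G. Weinstein and S. Yamada, \emph{Proof of the Riemannian Penrose inequality with charge for multiple black holes}, J. Differential Geom. 106 (2017).
\bibitem[MS15]{MS} C. Mantoulidis and R. Schoen, \emph{On the Bartnik mass of apparent horizons}, Classical Quantum Gravity 32 (2015).
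\bibitem[MY26]{MY} L. Mazurowski and X. Yao, \emph{A positive mass theorem for continuous metrics}, arXiv:2606.19123.
\bibitem[Maz11]{Maz} V. Maz'ya, \emph{Sobolev Spaces}, 2nd ed., Springer, 2011.
\bibitem[Pen73]{Pen} R. Penrose, \emph{Naked singularities}, Ann. New York Acad. Sci. 224 (1973).
\bibitem[SY79]{SY} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979).
\bibitem[Xu24]{Xu} K. Xu, \emph{Isoperimetry and the properness of weak inverse mean curvature flow}, Calc. Var. Partial Differential Equations 63 (2024).
\end{thebibliography}

\end{document}
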